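# Non-existence of universal topological groups of uncountable weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uspenskij proved in 1986 that there is a universal topological group of countable weight. Whether there is one of weight τ has been open for every uncountable τ. We prove in ZFC that there is none if τ is uncountable and regular, if τ ≥ ℶ_ω, or if ℵ₀ < τ < ℵ_τ. We also prove that there is none for τ = 2^ℵ₀. Under GCH, or if 0^# does not exist, there is none of any uncountable weight. In all these cases, 2^τ groups of weight τ are needed to contain all groups of weight τ between them.

## 1. Introduction

All topological groups are Hausdorff. An *embedding* is a topological group isomorphism onto a subgroup. A group H is *universal of weight τ* if it has weight at most τ and every topological group of weight at most τ embeds in it.

### Previous results

Uspenskij showed that the homeomorphism group of the Hilbert cube [U1] and the isometry group of the Urysohn space [U2] are universal of weight ℵ₀. Ben Yaacov [BY] added the linear isometry group of the Gurarij space. The following question is recorded in Pestov's survey [P, §2.3].

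> Let τ > ℵ₀ be a cardinal. Does there exist a universal topological group of weight τ?

Uspenskij [U3, Theorem 1.7] proved that every topological group embeds in the isometry group of a complete ω-homogeneous Urysohn space of the same weight. That space, however, depends on the group.

For uncountable τ = τ^{<τ}, the natural candidate was the isometry group of Katětov's τ-homogeneous universal metric space. Mbombo and Pestov [MP] proved that this group is not universal. They point out that the question is open for *every* uncountable cardinal, and Iliadis [I] also lists it as open. I know of no uncountable cardinal for which it has been answered, even consistently.

### New results

**Theorem A.** *Let τ be an uncountable cardinal. There is no universal topological group of weight τ in each of the following cases:*

1. *τ is regular;*
2. *τ ≥ ℶ_ω;*
3. *τ < ℵ_τ;*
4. *τ^ℵ₀ < 2^τ;*
5. *0^# does not exist.*

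*Moreover, in each case 2^τ is the least size of a family of groups of weight at most τ such that every group of weight at most τ embeds in a member of the family.*

In particular, the answer is negative in ZFC for ℵ₁, ℵ_ω and 2^ℵ₀. Under GCH, cases 1 and 2 cover all uncountable cardinals. For τ as in the theorem, Homeo([0,1]^τ) is not universal, and neither is the isometry group of any metric space of density τ.

The theorem falls short of a ZFC answer for all τ in one place. A cardinal that it does not cover must be singular and satisfy τ = ℵ_τ < ℶ_ω, and 0^# must exist. I do not settle that case.

The only cardinal arithmetic in the proof is the following covering property.

**Cov(τ, μ):** there are infinite regular cardinals λ < κ ≤ τ and a family 𝒫 of at most μ subsets of τ, each of size less than κ, such that every function λ → τ maps some unbounded subset of λ into a member of 𝒫.

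For uncountable regular τ, the property Cov(τ, τ) is trivial: take λ = ω, κ = τ, and let 𝒫 consist of the proper initial segments of τ.

**Theorem B.** *Suppose that ℵ₀ < τ ≤ μ and that Cov(τ, μ) holds. Then there are topological groups G_Σ of weight τ, indexed by a set of size 2^τ, such that for every topological group H of weight at most τ, the group G_Σ embeds in H for at most μ indices Σ.*

Each G_Σ is a semidirect product of a Banach space and a permutation group.

### Method and credits

The construction in §2 resembles one of Kwiatkowska, Sullivan and Winkel [KSW]. To make an amalgam functorial, they use many labelled copies of each extension and let the labels determine the amalgam. They apply this to countable Fraïssé structures.

Here we amalgamate labelled copies of an uncountable metric space (§2). The resulting space has so many isometries that any embedding of an associated group into H places a prescribed graph inside H. Distances from every point of H to this graph are then approximately determined by finitely many vertices (§3). Iterated limits show that one group H can hold only a few graphs in this way (§§4–6). In §5, uncountably many copies of a single one-point extension give the final contradiction.

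Several other ingredients have precedents.

- Equivariant homogenisation of metric spaces is due to Uspenskij [U3]. We need an additional finite-control property, so we give a full construction.
- Mbombo and Pestov [MP] use the fact that continuity of an action constrains the distance functions of all points of the ambient space.
- Iterated limits go back to Grothendieck [G].
- Coding stationary sets in linear orders is a standard device of non-structure theory. Refuting universality by counting invariants follows Kojman and Shelah [KS].

## 2. Homogeneous envelopes with finite control

In this section a *space* is a metric space with distances in ℚ ∩ [0,1]. We write Iso(A) for the group of surjective isometries of A.

An extension B ⊇ A is *finitely controlled over A* if for each w ∈ B there is a finite F ⊆ A such that, for all x, x′ ∈ A,

$$d(x,u)=d(x',u)\ \text{ for all }u\in F\quad\Longrightarrow\quad d(x,w)=d(x',w).$$

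We then say that F *controls* w. If C is finitely controlled over B, and B over A, then C is finitely controlled over A.

**Lemma 2.1.** *Every infinite space A has a finitely controlled extension B with |B| = |A| such that every isometry between finite subsets of A, and every element of Iso(A), extends to an element of Iso(B).*

*Proof.* Let Φ be the free group with one generator t_p for each isometry p between non-empty finite subsets of A. Regard Φ × A as a family of copies of A labelled by Φ. For g ∈ Φ and x ∈ dom p, declare (gt_p, x) and (g, p(x)) to be *linked* to each other. The links lying over one edge of the Cayley tree of Φ form an isometry between finite subsets of the two corresponding copies.

A *chain* from (g,x) to (h,y) is a sequence of triples (g_i, u_i, v_i), 0 ≤ i ≤ n, such that

- (g₀,u₀) = (g,x) and (g_n,v_n) = (h,y);
- (g_i,v_i) is linked to (g_{i+1},u_{i+1}) for each i < n.

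Its length is Σ_i d(u_i,v_i). Let D be the infimum of the lengths of chains, truncated at 1, with D = 1 if there is no chain. This is a pseudometric on Φ × A.

Suppose that g_{i−1} = g_{i+1} in some chain. Then d(v_{i−1},u_{i+1}) = d(u_i,v_i). So replacing the three triples numbered i−1, i, i+1 by (g_{i−1},u_{i−1},v_{i+1}) does not increase the length. It therefore suffices to consider chains that follow the geodesic from g to h in the Cayley tree. There are finitely many such chains with given endpoints. Hence D takes rational values, and D((g,x),(g,y)) = d(x,y).

Let B be the metric quotient of (Φ × A, D), and identify A with {1} × A. Then |B| = |A|.

A point of A controls itself. Now let h ≠ 1. Let F be the finite set of points of {1} × A involved in links over the first edge of the geodesic from 1 to h. The length of a geodesic chain from (1,x) to (h,y) depends on x only through d(x,v₀), where v₀ ∈ F. So F controls (h,y).

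Left multiplication by Φ preserves links, and so gives isometries of B. For x ∈ dom p, the generator t_p sends (1,x) to (t_p,x), which equals (1,p(x)) in B. Thus t_p extends p.

Finally, let σ ∈ Iso(A). Let σ_* be the automorphism of Φ that sends t_p to t_{σpσ⁻¹}. The bijection (g,x) ↦ (σ_*g, σx) and its inverse preserve links and lengths. So it induces an element of Iso(B) extending σ. ∎

Iterating ω times and taking the union gives the following.

**Corollary 2.2.** *Every infinite space A has a finitely controlled extension X with |X| = |A| in which every isometry between finite subsets extends to an element of Iso(X).* ∎

## 3. A group that carries a graph into every overgroup

**Definition 3.1.** Let Z be a graph and (Y,ρ) a pseudometric space. A map f : Z → Y is *controlled* if the following two conditions hold.

- **(C1)** There are reals r ≠ s such that, for distinct x, y ∈ Z, the distance ρ(fx,fy) is r if x and y are adjacent, and s otherwise.
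- **(C2)** For every h ∈ Y and ε > 0 there is a finite F ⊆ Z such that |ρ(h,fx) − ρ(h,fx′)| < ε whenever x, x′ ∈ Z∖F have the same neighbours in F.

Call a family ℛ of continuous left-invariant pseudometrics on a topological group H, all bounded by 1, *generating* if every neighbourhood of 1 contains {h : ρ(1,h) < 1} for some ρ ∈ ℛ. By the Birkhoff–Kakutani construction, a group of weight at most τ has a generating family of size at most τ.

**Proposition 3.2.** *Let Z be a graph of uncountable cardinality τ with at least one edge and one non-edge. There is a topological group G(Z) of weight τ with the following property. If G(Z) embeds in H and ℛ is a generating family on H, then there is a controlled map Z → (H,ρ) for some ρ ∈ ℛ.*

*Proof.* **The group.** Let A = Z × ω × ω₁, regarded as a family of copies Z_{n,α} of Z. Give distinct points of Z_{n,α} distance 2^{−n−1} if they are adjacent, and 2^{−n} otherwise. Give points in different copies distance 1. This makes A a space. Let X ⊇ A be as in Corollary 2.2.

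Let Γ = Iso(X), with the permutation topology: the pointwise stabilisers Γ_F of finite sets F ⊆ X form a neighbourhood base at 1. Put e_x = d(x,·) ∈ ℓ^∞(X), so that ‖e_x − e_y‖ = d(x,y). Let E be the closed linear span of the e_x.

The group Γ acts on E by linear isometries, with γ·e_x = e_{γx}. This action is jointly continuous, because it is isometric and the vectors with open stabiliser are dense. Define

$$G=G(Z)=E\rtimes\Gamma .$$

Both factors have weight at most τ, and E contains a uniformly discrete set of size τ. So G has weight τ. We write G multiplicatively, so that γe_xγ⁻¹ = e_{γx}.

**Two inequalities.** Suppose that G is a topological subgroup of H. The set V = {eγ : e ∈ E, ‖e‖ < 1, γ ∈ Γ} is open in G. Choose ρ ∈ ℛ such that every g ∈ G with ρ(1,g) < 1 lies in V.

By left invariance, ρ(b, bγ⁻¹) = ρ(1,γ) for all b ∈ H. Thus e_{γx} is at distance ρ(1,γ) from the product γe_x. Using left invariance again, we obtain for all x, y ∈ X, γ ∈ Γ and h ∈ H

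$$|\rho(e_{\gamma x},e_{\gamma y})-\rho(e_x,e_y)|\le 2\rho(1,\gamma),\tag{3.1}$$

$$|\rho(h,e_{\gamma x})-\rho(h,e_x)|\le \rho(1,\gamma)+\rho(h,\gamma h).\tag{3.2}$$

**Condition (C1).** For each m ≥ 1 choose a finite F_m ⊆ X such that ρ(1,γ) < 1/m for all γ ∈ Γ_{F_m}. Some countable C ⊆ A contains a controlling set for each point of ⋃_m F_m. Choose α < ω₁ such that W = ⋃_n Z_{n,α} is disjoint from C. Every point of W is at distance 1 from every point of C. Hence d(w,·) is constant on W for each w ∈ ⋃_m F_m.

Let x, y, x′, y′ ∈ W satisfy d(x,y) = d(x′,y′). For each m, the assignment that fixes F_m pointwise and sends x ↦ x′ and y ↦ y′ preserves distances. It therefore extends to an element of Γ_{F_m}. Applying (3.1) and letting m → ∞ gives ρ(e_x,e_y) = ρ(e_{x′},e_{y′}).

So there is a function ψ on {2^{−n} : n < ω} such that

$$\rho(e_x,e_y)=\psi(d(x,y))\qquad\text{for distinct }x,y\in W.$$

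The element e_x⁻¹e_y lies in E and has norm d(x,y). Hence ψ(1) = 1 by the choice of ρ, and ψ(2^{−n}) → 0 by the continuity of ρ. Fix n with ψ(2^{−n−1}) ≠ ψ(2^{−n}), and put f(z) = e_{(z,n,α)}. Then (C1) holds.

**Condition (C2).** Given h ∈ H and ε > 0, choose a finite F′ ⊆ X such that ρ(1,γ) + ρ(h,γh) < ε for all γ ∈ Γ_{F′}. Choose a finite F″ ⊆ A that controls every point of F′, and put F = {z : (z,n,α) ∈ F″}.

Suppose that x, x′ ∈ Z∖F have the same neighbours in F. Then (x,n,α) and (x′,n,α) have the same distances to the points of F″, and hence to the points of F′. So some γ ∈ Γ_{F′} sends the first point to the second. Now (3.2) gives (C2). ∎

## 4. Iterated limits

Fix a pseudometric space (Y,ρ). From now on, every sequence is indexed by an infinite regular cardinal, called its *length*. We will repeatedly use the fact that a convergent real sequence of uncountable regular length is eventually constant.

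Call a sequence u = (u_i) in Y a *thread* if

$$\hat u(h)=\lim_i\rho(u_i,h)$$

exists for every h ∈ Y. The function û is then 1-Lipschitz. For threads u and v put

$$[u,v]=\lim_i \hat v(u_i),\qquad \Delta(u,v)=[u,v]-[v,u],$$

whenever these limits exist. Note that [u,v] depends on v only through v̂.

**Lemma 4.1.** *If the threads u and v have different lengths, then [u,v] and [v,u] exist and are equal.*

*Proof.* Say that u has length θ and v has length θ′ > θ. For each i < θ, the sequence j ↦ ρ(u_i,v_j) is eventually constant. Since θ′ is regular, there is j₀ such that ρ(u_i,v_j) = v̂(u_i) for all i < θ and all j ≥ j₀. Taking the limit in i gives û(v_j) = lim_i v̂(u_i) for all j ≥ j₀. ∎

**Lemma 4.2 (change of length).** *Let u, v be threads of length θ, and let u′, v′ be threads of length θ′ ≠ θ. Suppose that û = û′ and v̂ = v̂′. Then Δ(u,v) and Δ(u′,v′) exist, and Δ(u′,v′) = −Δ(u,v).*

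*Proof.* By Lemma 4.1,

$$[u,v]=[u,v']=[v',u]=[v',u'],\qquad [v,u]=[v,u']=[u',v]=[u',v'].\qquad ∎$$

**Lemma 4.3 (reflection).** *Let u, v be threads of the same uncountable length θ, and suppose that Δ(u,v) exists. Then there is a club C ⊆ θ with the following property. If (δ_n)_{n<ω} is strictly increasing with supremum in C, and u′ = (u_{δ_n})_n and v′ = (v_{δ_n})_n are threads, then Δ(u′,v′) = Δ(u,v).*

*Proof.* Choose ξ₀ < θ such that v̂(u_ξ) = [u,v] and û(v_ξ) = [v,u] for all ξ ≥ ξ₀. For each ξ < θ choose c(ξ) < θ such that

$$\rho(u_\xi,v_\eta)=\hat v(u_\xi)\quad\text{and}\quad\rho(v_\xi,u_\eta)=\hat u(v_\xi)\qquad\text{for all }\eta\ge c(\xi).$$

Let C be the club of limit ordinals above ξ₀ that are closed under c. Suppose that δ = sup δ_n ∈ C. For ξ₀ ≤ ξ < δ we have δ_n ≥ c(ξ) for all large n, and so v̂′(u_ξ) = v̂(u_ξ) = [u,v]. Hence [u′,v′] = [u,v]. Symmetrically, [v′,u′] = [v,u]. ∎

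Threads will come from graphs. An injective sequence of vertices of a graph Z *converges* if every vertex of Z is either eventually adjacent or eventually non-adjacent to its terms. Two injective sequences are *equivalent*, written ≈, if both converge and the same vertices are eventually adjacent to their terms. They may have different lengths.

**Lemma 4.4.** *A controlled map sends convergent sequences to threads. It sends equivalent sequences to threads u, u′ with û = û′.*

*Proof.* Given h and ε, take F as in (C2). All sufficiently late terms of two equivalent sequences lie outside F and have the same neighbours in F. So the distances from h to their images differ pairwise by less than ε. Both real sequences of distances are therefore Cauchy, and they have the same limit. ∎

## 5. A family of incompatible graphs

Fix λ < κ and 𝒫 witnessing Cov(τ, μ). Replacing κ by max(κ, cf τ), we may assume that κ ≥ cf τ. Choose uncountable regular cardinals κ_i ≤ τ, for i < κ, with supremum τ. Repetitions are allowed. If τ is regular, take κ_i = τ for all i.

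For every uncountable regular θ, the set {δ < θ : cf δ = ω} can be partitioned into θ stationary sets [J, Theorem 8.10]. Fix partitions into stationary sets

$$\{\delta<\kappa:\operatorname{cf}\delta=\omega\}=\bigsqcup_{i<\kappa}T_i,\qquad \{\xi<\kappa_i:\operatorname{cf}\xi=\omega\}=\bigsqcup_{\zeta<\kappa_i}S_{i,\zeta}.$$

For δ < κ, put i(δ) = i if δ ∈ T_i, and put i(δ) = 0 if δ lies in no T_i. Let J = {(i,ζ) : i < κ, ζ < κ_i}, so that |J| = τ. For Σ ⊆ J put

$$S_i^\Sigma=\bigcup\{S_{i,\zeta}:(i,\zeta)\in\Sigma\}.$$

For each Σ ⊆ J we define a linear order L_Σ. Each of its points is called either a *row* or a *column*.

- The order begins with rows a_α and columns b_α for α < λ, arranged so that a_α < b_α < a_β whenever α < β.
- After these come intervals B_{δ,ξ}, called *blocks*, for δ < κ and ξ < κ_{i(δ)}. They are ordered *decreasingly* in δ and then *increasingly* in ξ:
$$B_{\delta,\xi}<B_{\delta',\xi'}\iff \delta>\delta'\ \text{ or }\ (\delta=\delta'\text{ and }\xi<\xi').$$
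- Each block consists of ℵ₁ rows and ℵ₁ columns. If ξ ∈ S^Σ_{i(δ)}, all rows of B_{δ,ξ} precede all its columns. Otherwise all its columns precede all its rows. The order among the rows of a block, and among its columns, is arbitrary.

Let Z_Σ be the graph on L_Σ in which a row x is adjacent to a column y exactly when x < y, and which has no other edges. It has cardinality τ.

Choose a row x_{δ,ξ} and a column y_{δ,ξ} in each block B_{δ,ξ}. Write a = (a_α)_{α<λ} and b = (b_α)_{α<λ}.

**Lemma 5.1.** *The following hold in Z_Σ.*

1. *a ≈ (x_{δ,0})_{δ<κ} and b ≈ (y_{δ,0})_{δ<κ}.*
2. *If (δ_n)_{n<ω} is strictly increasing with supremum δ < κ, then*
$$(x_{\delta_n,0})_n\approx(x_{\delta,\xi})_{\xi<\kappa_{i(\delta)}}\quad\text{and}\quad(y_{\delta_n,0})_n\approx(y_{\delta,\xi})_{\xi<\kappa_{i(\delta)}}.$$
3. *If (ξ_n)_{n<ω} is strictly increasing with supremum ξ < κ_{i(δ)}, then (x_{δ,ξ_n})_n and (y_{δ,ξ_n})_n converge. If ξ ∈ S^Σ_{i(δ)}, the first is equivalent to every injective sequence of rows of B_{δ,ξ}. Otherwise, the second is equivalent to every injective sequence of columns of B_{δ,ξ}.*

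*Proof.* In each part consider a cut of L_Σ:

- in 1, the cut between the initial part and all the blocks;
- in 2, the cut immediately to the right of ⋃_ξ B_{δ,ξ};
- in 3, the cut immediately to the left of B_{δ,ξ}.

For each row sequence listed, a column to the right of the cut is eventually greater than its terms, and a column to the left is eventually smaller. So the sequence converges, and its eventual neighbours are exactly the columns to the right of the cut.

In the same way, each column sequence listed converges, and its eventual neighbours are exactly the rows to the left of the cut.

For the sequences inside B_{δ,ξ} in part 3, this uses the fact that they lie in the first half of the block. No point of the opposite kind then lies between their terms and the cut. ∎

The next proposition compares the rows of one graph with the columns of another.

**Proposition 5.2.** *Let f : Z_Σ → Y and f′ : Z_{Σ′} → Y be controlled maps into the same pseudometric space. Then Δ(fa, f′b) exists. If it is non-zero, then Σ ⊆ Σ′.*

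*Proof.* Throughout, rows are taken in Z_Σ and columns in Z_{Σ′}. We use Lemma 4.4 without further mention.

Since λ ≠ κ, Lemmas 5.1(1) and 4.2 show that Δ₀ = Δ(fa,f′b) exists and that

$$\Delta\big((fx_{\delta,0})_{\delta<\kappa},\,(f'y_{\delta,0})_{\delta<\kappa}\big)=-\Delta_0.$$

Suppose that (i,ζ) ∈ Σ∖Σ′. We show that Δ₀ = 0.

Apply Lemma 4.3 to the last pair of threads. Choose δ ∈ T_i in the resulting club, and a strictly increasing sequence (δ_n) with supremum δ. The corresponding subsequences are threads by Lemma 5.1(2). Hence

$$\Delta\big((fx_{\delta_n,0})_n,\,(f'y_{\delta_n,0})_n\big)=-\Delta_0.$$

Since i(δ) = i and κ_i ≠ ω, Lemmas 5.1(2) and 4.2 give

$$\Delta\big((fx_{\delta,\xi})_{\xi<\kappa_i},\,(f'y_{\delta,\xi})_{\xi<\kappa_i}\big)=\Delta_0.$$

Apply Lemma 4.3 again. Choose ξ ∈ S_{i,ζ} in the resulting club, and a strictly increasing sequence (ξ_n) with supremum ξ. The corresponding subsequences are threads by Lemma 5.1(3). Hence

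$$\Delta\big((fx_{\delta,\xi_n})_n,\,(f'y_{\delta,\xi_n})_n\big)=\Delta_0.$$

Now ξ ∈ S_i^Σ∖S_i^{Σ′}. Let u be the image under f of an injective ω₁-sequence of rows of the block B_{δ,ξ} of L_Σ. Let v be the image under f′ of an injective ω₁-sequence of columns of the block B_{δ,ξ} of L_{Σ′}. By Lemmas 5.1(3) and 4.2,

$$\Delta(u,v)=-\Delta_0.$$

In particular [u,v] exists, so there is η₀ < ω₁ with v̂(u_η) = [u,v] for all η ≥ η₀. Let u′ = (u_{η₀+n})_{n<ω}. This is again the image of an injective sequence of rows of the same block. So by Lemma 5.1(3) it is a thread with û′ = û. Since u′ and v have different lengths, Lemma 4.1 gives

$$[u,v]=[u',v]=[v,u']=[v,u].$$

Thus Δ₀ = 0. ∎

## 6. Proof of Theorem B

**Proposition 6.1.** *Let (Y,ρ) be a pseudometric space of density at most τ. Then there are at most μ sets Σ ⊆ J for which a controlled map Z_Σ → Y exists.*

*Proof.* Let Q ⊆ Y be dense, with |Q| ≤ τ. Pull the members of 𝒫 back along an injection Q × Q → τ, and replace each resulting set of pairs by the set of their coordinates. This gives a family 𝒫′ of at most μ subsets of Q, each of size less than κ, with the following property: for every λ-sequence of pairs from Q, some P ∈ 𝒫′ contains both coordinates for an unbounded set of indices.

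Suppose that f : Z_Σ → Y is controlled, with values r and s as in (C1). Let p and q be the limit functions of the threads fa and fb respectively. By (C1) and the definition of Z_Σ,

$$q(fa_\alpha)=r,\qquad p(fb_\alpha)=s\qquad\text{for all }\alpha<\lambda.\tag{6.1}$$

We attach to Σ a code (ε, s₀, P, w, w′), chosen as follows.

- Choose rationals ε > 0 and s₀ with |r − s| > 10ε and |s − s₀| < ε.
- Approximate each pair (fa_α, fb_α) to within ε by a pair from Q. This gives P ∈ 𝒫′ such that, for unboundedly many α, both fa_α and fb_α are within ε of points of P.
- By Lemma 5.1(1), the threads (fx_{δ,0})_{δ<κ} and (fy_{δ,0})_{δ<κ} have limit functions p and q. Since κ is regular and uncountable and |P| < κ, there is δ < κ such that p = ρ(fx_{δ,0},·) and q = ρ(fy_{δ,0},·) on P. Choose w, w′ ∈ Q within ε of fx_{δ,0} and fy_{δ,0} respectively. Then
$$|p-\rho(w,\cdot)|\le\varepsilon\quad\text{and}\quad|q-\rho(w',\cdot)|\le\varepsilon\qquad\text{on }P.\tag{6.2}$$

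There are at most μ possible codes. It remains to show that the code determines Σ.

Suppose that Σ′ receives the same code, from a controlled map f′ with corresponding data r′, s′, p′, q′. By (6.2), the functions |p − p′| and |q − q′| are at most 2ε on P. Since p, p′, q, q′ are 1-Lipschitz, these differences are at most 4ε at every point within ε of P.

By Proposition 5.2, the limits

$$[fa,f'b]=\lim_\alpha q'(fa_\alpha),\qquad [f'b,fa]=\lim_\alpha p(f'b_\alpha)$$

exist. Evaluate the first along the unbounded set of α for which fa_α is within ε of P. Evaluate the second along the corresponding set for f′b_α. Using (6.1) for f and for f′, we get

$$\big|[fa,f'b]-r\big|\le4\varepsilon,\qquad\big|[f'b,fa]-s'\big|\le4\varepsilon.$$

Also |s − s′| < 2ε. Hence |Δ(fa,f′b)| ≥ |r − s| − 10ε > 0, and Proposition 5.2 gives Σ ⊆ Σ′. Exchanging the roles of Σ and Σ′ gives Σ′ ⊆ Σ. ∎

*Proof of Theorem B.* For Σ ⊆ J let G_Σ = G(Z_Σ), as in Proposition 3.2. Let H have weight at most τ, and fix a generating family ℛ on H with |ℛ| ≤ τ. Each pseudometric space (H,ρ) with ρ ∈ ℛ has density at most τ, because ρ is continuous.

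If G_Σ embeds in H, then by Proposition 3.2 there is a controlled map Z_Σ → (H,ρ) for some ρ ∈ ℛ. By Proposition 6.1, this happens for at most τ·μ = μ sets Σ. ∎

## 7. Proof of Theorem A

We use two results of set theory, both only for singular τ.

**Shelah's revised GCH theorem** [S, Theorem 0.1(a)]. *Let τ ≥ ℶ_ω. For every sufficiently large regular λ < ℶ_ω there is a family of τ subsets of τ, each of size λ, such that every subset of τ of size λ is contained in the union of fewer than λ members of the family.*

**Jensen's covering theorem** [J, Theorem 18.30]. *If 0^# does not exist, then every uncountable set of ordinals is contained in a constructible set of the same cardinality.*

We also use the following elementary fact.

(∗) If λ is an infinite regular cardinal and θ is an infinite cardinal with cf θ ≠ λ, then every function λ → θ is bounded on an unbounded subset of λ.

Indeed, if cf θ > λ the whole function is bounded. If cf θ < λ, apply the pigeonhole principle to a cofinal sequence in θ of length cf θ.

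**Lemma 7.1.** *In cases 1, 2, 3 and 5 of Theorem A, Cov(τ, τ) holds. For every uncountable τ, Cov(τ, τ^ℵ₀) holds.*

*Proof.* For the last assertion take λ = ω, κ = ω₁, and let 𝒫 consist of all countable subsets of τ. Case 1 was treated in the introduction. So assume that τ is singular. In each remaining case we find a regular λ < τ and a suitable family of sets of size at most λ, and we take κ = λ⁺.

*Case 2.* Take λ and the family given by Shelah's theorem. The range of a function λ → τ is covered by fewer than λ members. Since λ is regular, one of these members has unbounded preimage.

*Case 3.* Write τ = ℵ_α, where α < τ. Choose a regular λ with α < λ < τ. No cardinal θ with λ < θ ≤ τ has cofinality λ: such a θ is either a successor cardinal or has cofinality at most α.

By induction on infinite cardinals θ ≤ τ, we construct a family 𝒫_θ of at most θ subsets of θ, each of size at most λ, such that every function λ → θ maps an unbounded set into a member of 𝒫_θ.

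For θ ≤ λ take 𝒫_θ = {θ}. For θ > λ, transport 𝒫_{|γ|} by a bijection to each infinite ordinal γ < θ, and let 𝒫_θ be the union of these families. By (∗), a function λ → θ maps an unbounded subset of λ into some such γ. That subset has order type λ, so the induction hypothesis applies to it. The family 𝒫_τ is as required.

*Case 5.* Choose λ ∈ {ℵ₁, ℵ₂} different from cf τ. Let 𝒫 consist of the bounded constructible subsets of τ of size at most λ. These sets all belong to L_τ, so |𝒫| ≤ τ. By Jensen's theorem, every bounded subset of τ of size at most λ is contained in a member of 𝒫. Now apply (∗). ∎

*Proof of Theorem A.* In each of the five cases, Lemma 7.1 gives a cardinal μ with τ ≤ μ < 2^τ such that Cov(τ, μ) holds.

Let ℋ be a family of groups of weight at most τ such that every group of weight at most τ embeds in a member of ℋ. By Theorem B, |ℋ|·μ ≥ 2^τ. Hence |ℋ| ≥ 2^τ. In particular, no single group is universal.

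Conversely, by [U3, Theorem 1.7], every group of weight at most τ embeds in the isometry group of a complete metric space of density at most τ, with the topology of pointwise convergence. Such an isometry group has weight at most τ. Up to isometry there are at most (2^ℵ₀)^τ = 2^τ such spaces. So a family of size 2^τ suffices. ∎

By Theorem B, a universal group of uncountable weight τ could exist only if Cov(τ, μ) failed for every μ < 2^τ. I do not know whether such a failure is consistent.
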